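\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,mathtools}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}^{n-1}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PV}{\operatorname{P.V.}}
\newcommand{\Per}{\operatorname{Per}_s}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\mathop{}\!d}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Nonlocal catenoids of every order]{Nonlocal catenoids of every order: existence and symmetry}
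\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nonlocal catenoids for every order $s\in(0,1)$ and in every dimension $n\ge3$. They were previously known in $\R^3$ for $s$ close to $1$. More generally, we show that every nonlocal Lawson cone in $\R^p\times\R^q$, stable or not, is the asymptotic cone of a smooth embedded hypersurface with zero nonlocal mean curvature.

Conversely, when $p+q\ge3$ we prove that every such hypersurface is, after a translation, $O(p)\times O(q)$-invariant with a monotone profile. No rate of convergence to the cone is assumed. This is a nonlocal form of the symmetry theorems of Schoen, Simon--Solomon and Mazet. Both results rest on maximum principles and a Hopf-type lemma for antisymmetric functions.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper deals with hypersurfaces of zero nonlocal mean curvature that are conical at infinity. We ask whether they exist and which symmetries they must have. For Lawson cones, we answer both questions by comparing a set with its mirror images.

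Nonlocal minimal surfaces were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS10}, and there is now an extensive regularity theory for minimisers, see \cite{SV13,CV13,BFV14,FV17}. Smooth complete examples are much scarcer. In the classical theory, the catenoid and its $O(p)\times O(q)$-invariant relatives are found by solving an ordinary differential equation, see for instance \cite{ABPRS05}. In the nonlocal theory the equation at one point involves the whole profile, so there is no initial value problem to solve. Minimisation is not available in general either, since singular cones are not minimising in low dimensions \cite{SV13,CV13}.

To state the results, fix $s\in(0,1)$ and integers $p,q\ge1$. Let $n=p+q$ and write points of $\R^n$ as $X=(x,y)\in\R^p\times\R^q$. The nonlocal mean curvature of a set $E$ at $X\in\partial E$ is
\[
H_E(X)=\PV\int_{\R^n}\frac{\chi_{\R^n\setminus E}(Y)-\chi_E(Y)}{|X-Y|^{n+s}}\dd Y .
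\]
We call $E$ \emph{stationary} if it is an open set of class $C^\infty$ and $H_E=0$ on $\partial E$. By a result of D\'avila, del Pino and Wei \cite{DdPW18}, there is exactly one $\alpha=\alpha(p,q,s)>0$ for which
\[
\cC=\{(x,y)\text{ s.t. }|y|<\alpha|x|\}
\]
has zero nonlocal mean curvature away from the origin. This is the \emph{nonlocal Lawson cone}. We say that $E$ is \emph{asymptotic to} $\cC$ if, as $R\to\infty$, we have $E/R\to\cC$ in $L^1_{\rm loc}(\R^n)$ and $\partial E/R\to\partial\cC$ smoothly, with multiplicity one, on compact subsets of $\R^n\setminus\{0\}$. A \emph{profile} is a smooth even function $h:\R\to(0,\infty)$ with $h'>0$ in $(0,\infty)$.

Our first result desingularises all of these cones.

\begin{thm}\label{thm:exist}
For all $s\in(0,1)$ and $p,q\ge1$ there is a profile $h$ with $h(0)=1$ such that
\[
E=\{(x,y)\text{ s.t. }|x|>h(|y|)\}
\]
is stationary and asymptotic to $\cC$.
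\end{thm}

The choices $(p,q)=(n-1,1)$ and $(p,q)=(1,n-1)$ give the following.

\begin{cor}\label{cor:cat}
For all $s\in(0,1)$ and $n\ge3$ there is a nonlocal catenoid in $\R^n$, namely a smooth, connected, properly embedded hypersurface of revolution with two ends and zero nonlocal mean curvature. There is also a hypersurface of revolution with zero nonlocal mean curvature that consists of two disjoint entire graphs.
\end{cor}

For $n=3$ and $s$ sufficiently close to $1$, surfaces of these two types were constructed in \cite{DdPW18} by perturbing the classical problem. To our knowledge, their existence for the other values of $s$ has remained open. Cozzi and Valdinoci \cite{CoV20} showed that a nonlocal catenoid, if it exists, has to grow at least linearly. Other examples known for every $s$ include the helicoid \cite{CDdP16} and the entire graphs over $\R^8$ of del Pino and Wei \cite{dPW26}. For recent work on the minimality and stability of the cones themselves, see \cite{dPW26,NP26,Pal26,GQWZ26}. Theorem~\ref{thm:exist} needs neither property. It also covers $p=q=1$, where it gives a pair of smooth curves in the plane whose blow-down is a cross. These have no classical counterpart.

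Our second result says that the shape in Theorem~\ref{thm:exist} is the only possible one.

\begin{thm}\label{thm:sym}
Let $s\in(0,1)$ and $n=p+q\ge3$. Suppose that $E$ is stationary and asymptotic to $\cC$. Then there is a profile $h$ such that, after a translation, either
\[
E=\{|x|>h(|y|)\}\quad\text{and}\quad h(t)=t/\alpha+O(t^{-\gamma}),
\]
or
\[
E=\{|y|<h(|x|)\}\quad\text{and}\quad h(t)=\alpha t+O(t^{-\gamma})
\]
as $t\to\infty$, where $\gamma=\gamma(p,q,s)>0$.
\end{thm}

No assumption is made on the topology, connectedness or Morse index of $\partial E$. When $q=1$, Theorem~\ref{thm:sym} is a nonlocal version of Schoen's theorem on minimal hypersurfaces with two ends \cite{Sch83}. When $p,q\ge2$ it corresponds to the theorems of Simon and Solomon \cite{SS86} and Mazet \cite{Maz17}. We follow their general plan, which is to analyse Jacobi fields at infinity and then move planes. The spectral information that this requires is explicit in the local case, and here it is supplied by Proposition~\ref{prop:liou}. In the local case one also deduces from the ordinary differential equation that the profile is unique up to scaling. We do not prove this in the nonlocal case.

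The tool shared by the two proofs comes from the work of Dipierro, Poggesi, Thompson and Valdinoci \cite{DPTV}. On antisymmetric functions, the fractional Laplacian acts as an operator on a half-space with a positive kernel. As a result, any positive mass in the half-space forces linear growth away from the plane of reflection. We use this idea in the following geometric form. Here $u_E=\chi_E-\chi_{\R^n\setminus E}$, and $\nu$ is the \emph{inner} unit normal.

\begin{prop}\label{prop:hopf}
Let $E$ be a stationary set such that
\begin{equation}\label{eq:area}
\cH(\partial E\cap B_R)\le CR^{n-1}\qquad\text{for all }R>0 .
\end{equation}
Let $\Pi=\{X\cdot e>\lambda\}$ with $e\in\Sph^{n-1}$, and let $Q$ be the reflection across $\partial\Pi$. Suppose that the antisymmetric function $w=u_E-u_E\circ Q$ is non-negative a.e.\ in $\Pi$ and is not a.e.\ zero. Then:
\begin{enumerate}
\item[(i)] there is no $X\in\Pi$ such that $X$ and $Q(X)$ both belong to $\partial E$;
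\item[(ii)] $\nu\cdot e>0$ on $\partial E\cap\partial\Pi$.
\end{enumerate}
\end{prop}

For the fractional Laplacian, see also \cite{FJ15,SoV19}. For bounded sets, Proposition~\ref{prop:hopf} is contained in the proofs of the nonlocal Alexandrov theorem in \cite{CFSW18,CFMN18}, and our proof is essentially theirs.

Such principles are normally used to prove symmetry, but we also use them for existence. They show that a convex and compact class of monotone functions is preserved by convolution followed by thresholding, which is one step of the scheme studied in \cite{CS10}. A fixed point theorem then replaces the missing initial value problem. Linear growth enters again in Lemma~\ref{lem:min}, where it shows that the resulting set is a minimiser at small scales, and hence smooth.

\medskip

Section~\ref{sec:max} contains the notation, the results that we quote, and the proof of Proposition~\ref{prop:hopf}. Theorem~\ref{thm:exist} is proved in Section~\ref{sec:exist}. Section~\ref{sec:jac} studies Jacobi fields, and Section~\ref{sec:sym} proves Theorem~\ref{thm:sym}. Two auxiliary lemmas are postponed to Appendix~\ref{sec:app}.

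\section{Preliminaries and maximum principles}\label{sec:max}

\subsection{Definitions and notation}
We write $E^c=\R^n\setminus E$, $\hat x=x/|x|$, $\hat y=y/|y|$, and
\[
K(Z)=|Z|^{-n-s},\qquad K_\eps(Z)=(\eps^2+|Z|^2)^{-\frac{n+s}2}.
\]
Let $I(A,B)=\int_A\int_BK(X-Y)\dd X\dd Y$, and define $I_\eps$ in the same way with $K_\eps$. The $s$-perimeter of $E$ in a ball $B$ is $\Per(E;B)=I(E\cap B,E^c)+I(E\setminus B,B\setminus E)$. A set with $\Per(E;B)<\infty$ minimises the $s$-perimeter in $B$ if and only if
\begin{equation}\label{eq:min}
I(A,E)\le I(A,E^c\setminus A)\qquad\text{for all measurable }A\subset B\setminus E,
\end{equation}
and the same holds with $E$ and $E^c$ exchanged, see \cite[Section 2]{CRS10}.

A \emph{Jacobi field} on $\partial E$ is a smooth function $\psi$, integrable against $(1+|Y|)^{-n-s}$, such that
\[
\cJ_E\psi(X):=\PV\int_{\partial E}\big(\psi(Y)-\nu(X)\cdot\nu(Y)\,\psi(X)\big)K(X-Y)\dd\cH(Y)=0
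\]
for all $X\in\partial E$. When $E=\cC$ the vertex is excluded, and we write $\Sigma=\partial\cC\setminus\{0\}$. Note that every stationary set asymptotic to $\cC$ satisfies \eqref{eq:area}.

We will use the following known facts.
\begin{enumerate}
\item[(F1)] Let $E$ be a minimiser in a ball centred at $X_0\in\partial E$. If $\partial E$ has a tangent ball at $X_0$, or is a Lipschitz graph near $X_0$, then $\partial E$ is smooth and $H_E=0$ near $X_0$. See \cite[Theorem 5.1 and Corollary 6.2]{CRS10}, \cite{BFV14} and \cite[Theorem 1.1]{FV17}.
\item[(F2)] If the boundaries of a sequence of minimisers in a ball converge in the Hausdorff sense to a smooth hypersurface, then they converge smoothly in smaller balls. This follows from \cite[Theorem 6.1]{CRS10} and the estimates of \cite{BFV14}.
\item[(F3)] Let $E$ be stationary. Let $U(\mathbf X)$, where $\mathbf X=(X,t)\in\R^n\times(0,\infty)$, be the bounded solution of $\operatorname{div}(t^{1-s}\nabla U)=0$ with trace $u_E$. Then $\Theta(R)=R^{s-n}\int_{\{|\mathbf X|<R\}}t^{1-s}|\nabla U|^2$ satisfies $\Theta(R)\le CR^{s-n}\Per(E;B_{2R})$ and
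\[
\Theta(R_2)-\Theta(R_1)=2\int_{\{R_1<|\mathbf X|<R_2\}}t^{1-s}\,\frac{|\mathbf X\cdot\nabla U|^2}{|\mathbf X|^{n+2-s}}\dd\mathbf X .
\]
See \cite[Section 7]{CRS10} for the bound, and \cite[Section 6]{MSW19} for the identity, which does not require minimality.
\item[(F4)] Let $F=\cC$, or let $F=E/R$ with $R$ large and $E$ stationary and asymptotic to $\cC$. Then Jacobi fields on $\partial F$ satisfy
\[
\|\psi\|_{C^k(\partial F\cap(B_4\setminus B_1))}\le C_k\Big(\|\psi\|_{L^\infty(\partial F\cap(B_8\setminus B_{1/2}))}+\int_{\partial F}\frac{|\psi(Y)|\dd\cH(Y)}{(1+|Y|)^{n+s}}\Big)
\]
for every $k$, with $C_k$ independent of $R$. This is the usual interior estimate for elliptic pseudo-differential operators \cite[Chapter 7]{Tay}. Indeed, in local charts $\cJ_F$ is such an operator of order $1+s$, with uniform symbol bounds, and the distant part of the integral is smooth.
\end{enumerate}

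Finally, a function on $\R^n$ is called \emph{monotone} if it depends only on $|x|$ and $|y|$, is non-decreasing in $|x|$, and is non-increasing in $|y|$. Let $\mathcal M$ be the set of monotone functions with values in $[-1,1]$. On any line parallel to a coordinate axis, such a function has variation at most $4$. Hence its total variation in $B_R$ is at most $CR^{n-1}$. It follows that $\mathcal M$ is a compact convex subset of $L^1(\R^n;e^{-|X|}\dd X)$, and that
\begin{equation}\label{eq:per}
\Per(E;B_R)\le CR^{n-s}\qquad\text{whenever }u_E\in\mathcal M .
\end{equation}

\subsection{Maximum principles}
If $\Pi$ is a half-space and $Q$ is the reflection across its boundary, then $|X-Y|<|Q(X)-Y|$ for all $X,Y\in\Pi$. This gives a weak maximum principle.

\begin{lem}\label{lem:weak}
If $u\in\mathcal M$, then $K_\eps*u$ is monotone.
\end{lem}

\begin{proof}
Clearly $K_\eps*u$ depends only on $|x|$ and $|y|$. Let $\Pi=\{x_1>\lambda\}$ with $\lambda>0$. The antisymmetric function $w=u-u\circ Q$ is non-negative in $\Pi$. Therefore, for $X\in\Pi$,
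\[
K_\eps*u(X)-K_\eps*u(Q(X))=\int_\Pi w(Y)\big(K_\eps(X-Y)-K_\eps(Q(X)-Y)\big)\dd Y\ge0 .
\]
Since $\lambda$ is arbitrary, $K_\eps*u$ is non-decreasing in $|x|$. The argument for $|y|$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hopf}]
If $X\in\Pi$ and $X,Q(X)\in\partial E$, then
\[
0=H_E(Q(X))-H_E(X)=\lim_{\delta\to0}\int_{\Pi\setminus B_\delta(X)}w(Y)\big(K(X-Y)-K(Q(X)-Y)\big)\dd Y>0 .
\]
This contradiction proves (i).

Now let $X\in\partial E\cap\partial\Pi$. We compute $e\cdot\nabla(K_\eps*u_E)(X)$ by differentiating first $u_E$ and then $K_\eps$, and find
\[
2\int_{\partial E}e\cdot\nu(Y)K_\eps(X-Y)\dd\cH(Y)=(n+s)\int_\Pi\frac{w(Y)\,(Y-X)\cdot e}{(\eps^2+|X-Y|^2)^{\frac{n+s+2}2}}\dd Y .
\]
The right-hand side is positive and increases as $\eps\searrow0$. The left-hand side tends to $-\infty$ if $e\cdot\nu(X)<0$, and by Lemma~\ref{lem:killing} it tends to $0$ if $e\cdot\nu(X)=0$. This proves (ii).
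\end{proof}

\begin{lem}\label{lem:graph}
Let $E$ be stationary and asymptotic to $\cC$, with $u_E\in\mathcal M$. Then there is a profile $h$ such that $E=\{|x|>h(|y|)\}$ if $0\notin E$, and $E=\{|y|<h(|x|)\}$ if $0\in E$.
\end{lem}

\begin{proof}
The set $E$ is symmetric about $\{x_1=0\}$. It is not symmetric about $\{x_1=\lambda\}$ for any $\lambda>0$, because otherwise it would be periodic in $x_1$ and $\cC$ would be invariant under translations in $x_1$. The same holds for $y_1$. We apply Proposition~\ref{prop:hopf}(ii) with $\Pi=\{x_1>\lambda\}$ and with $\Pi=\{y_1<\lambda\}$. By rotation invariance we obtain, on $\partial E$,
\begin{equation}\label{eq:signs}
\nu\cdot(x,0)>0\ \text{ if }x\ne0,\qquad \nu\cdot(0,y)<0\ \text{ if }y\ne0 .
\end{equation}
Since $E=-E$ and $E$ is smooth, $0\notin\partial E$. Suppose that $0\notin E$. By monotonicity, $E$ misses a cylinder $\{|x|<\delta\}$. On the other hand, for fixed $y$ we have $(x,y)\in E$ when $|x|$ is large. By \eqref{eq:signs}, each ray $t\mapsto(t\hat x,y)$ crosses $\partial E$ exactly once, and transversally. The implicit function theorem gives a smooth even $h$, and \eqref{eq:signs} gives $h'>0$ in $(0,\infty)$. The case $0\in E$ is analogous.
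\end{proof}

\section{Existence}\label{sec:exist}

In this section we prove Theorem~\ref{thm:exist}. We begin with a regularised problem whose solution is forced to pass through $X_\star=(e_1,0)$.

\begin{lem}\label{lem:fixed}
For each $\eps>0$ there is a continuous increasing function $h_\eps:[0,\infty)\to[1,\infty)$ with $h_\eps(0)=1$ such that $E_\eps=\{|x|>h_\eps(|y|)\}$ satisfies
\begin{equation}\label{eq:approx}
|K_\eps*u_{E_\eps}(X)|\le\eps|X|^2\qquad\text{for all }X\in\partial E_\eps .
\end{equation}
\end{lem}

\begin{proof}
For $(u,\theta)\in\mathcal M\times[0,1]$ let
\[
V_{u,\theta}(X)=K_\eps*u(X)+\eps\big(\theta|x|^2-(1-\theta)|y|^2\big).
\]
This function is continuous, and it is monotone by Lemma~\ref{lem:weak}. It is strictly monotone in at least one of $|x|$ and $|y|$, so its zero set has measure zero. If $(u_j,\theta_j)\to(u,\theta)$, then $V_{u_j,\theta_j}\to V_{u,\theta}$ pointwise, and hence the signs converge a.e. Therefore
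\[
(u,\theta)\longmapsto\Big(\sgn V_{u,\theta},\ \min\big\{1,\max\{0,\theta-V_{u,\theta}(X_\star)\}\big\}\Big)
\]
maps $\mathcal M\times[0,1]$ continuously into itself. By Schauder's theorem it has a fixed point $(u,\theta)$. Write $V=V_{u,\theta}$.

Suppose that $\theta=1$. Then $V(X_\star)\le0$, so $\{V\le0\}$ is non-empty. The number $\ell=\sup\{|x|\text{ s.t. }V(x,y)\le0\}$ is finite because $K_\eps*u$ is bounded. Since $u\ge\sgn(|x|-\ell)$ a.e., we have
\[
V\ge K_\eps*\sgn(|x|-\ell).
\]
The right-hand side is a continuous function of $|x|$ alone. It is positive at $|x|=\ell$, since the cylinder $\{|x|\le\ell\}$ fills only part of a supporting half-space. This contradicts the definition of $\ell$. If $\theta=0$, then $V(X_\star)\ge0$, and we reach a contradiction in the same way using $\sup\{|y|\text{ s.t. }V(x,y)\ge0\}$.

Hence $0<\theta<1$, which forces $V(X_\star)=0$. Moreover, $V$ increases strictly to $+\infty$ in $|x|$ and decreases strictly in $|y|$. Thus $E_\eps=\{V>0\}$ has the required form. Finally, $u=u_{E_\eps}$ a.e.\ and $V=0$ on $\partial E_\eps$, which gives \eqref{eq:approx}.
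\end{proof}

Next we show that neither $E_\eps$ nor its complement can collapse.

\begin{lem}\label{lem:nocollapse}
There is $\eta=\eta(n,s)\in(0,1)$ such that, for each $t>0$ and all sufficiently small $\eps$,
\[
\eta t-1\le h_\eps(t)\le1+t/\eta .
\]
\end{lem}

\begin{proof}
Let $F$ be either $\overline{E_\eps}$ or $E_\eps^c$, so that $F$ is closed and contains $X_\star$. Fix $R>0$ and $e\in\Sph^{n-1}$. We claim that, for a suitable $\eta\le1/8$ and all small $\eps$,
\begin{equation}\label{eq:slab}
F\cap B_R(X_\star)\not\subset\{|(X-X_\star)\cdot e|\le\eta R\}.
\end{equation}
Suppose otherwise, and let $X$ be a point of $F$ nearest to $X_\star+Re/4$. Then $X\in\partial E_\eps$, $|X-X_\star|\le R/2$, and a ball of radius $R/8$ touches $F$ from outside at $X$.

Let $\sigma\in(0,1/8)$ and $\eps\le\sigma R$. We split $K_\eps*u_F(X)$ into three parts. The ball $B_{\sigma R}(X)$ contributes at most $C\sigma^{1-s}R^{-s}$, as one sees by pairing the exterior ball with its reflection through $X$. In $B_{R/2}(X)\setminus B_{\sigma R}(X)$ we have $u_F=-1$ outside a set of measure at most $C\eta R^n$. The rest of $\R^n$ contributes at most $CR^{-s}$. Altogether,
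\[
K_\eps*u_F(X)\le R^{-s}\big(C-c\,\sigma^{-s}+C\eta\,\sigma^{-n-s}\big).
\]
Choosing first $\sigma$ and then $\eta$ small makes this at most $-R^{-s}$. For small $\eps$ this contradicts \eqref{eq:approx}, and \eqref{eq:slab} follows.

Taking $F=\overline{E_\eps}$ and $e=(0,e_1)$ in \eqref{eq:slab} gives $h_\eps(\eta R)\le1+R$. Taking $F=E_\eps^c$ and $e=(e_1,0)$ gives $h_\eps(R)\ge\eta R-1$.
\end{proof}

By Helly's theorem, along a sequence $\eps\to0$ the functions $h_\eps$ converge, outside a countable set, to a non-decreasing right-continuous function $h$ with
\begin{equation}\label{eq:hbounds}
\max\{1,\eta t-1\}\le h(t)\le1+t/\eta\qquad\text{for all }t\ge0 .
\end{equation}
From now on $\eps$ belongs to this sequence and $E=\{|x|>h(|y|)\}$. This set is open, $u_E\in\mathcal M$, and $u_{E_\eps}\to u_E$ a.e.

The proof of the next lemma localises the calibration argument of Cabr\'e \cite{Cab20}. The translates of $E$ are ordered only locally, which creates an error. The error is absorbed by a term that is linear in the displacement and comes from outside the ball, as in the barrier of \cite{DPTV}.

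\begin{lem}\label{lem:min}
For each $X_0=(x_0,y_0)\in\partial E$ there is $r>0$ such that $E$ minimises the $s$-perimeter in $B_r(X_0)$. If $y_0\neq0$, we may take $r=c(n,s)\min\{|x_0|,|y_0|\}$, and $\partial E\cap B_r(X_0)$ is a graph with a universal Lipschitz constant.
\end{lem}

\begin{proof}
We first find orthonormal coordinates $(z',z_n)$ centred at $X_0$, and numbers $L\ge1$ and $R>0$, with the following two properties.
\begin{enumerate}
\item[(a)] For small $\eps$, the set $E_\eps$ coincides in $\{|z'|<R,\ |z_n|<3LR\}$ with the epigraph $\{z_n>g_\eps(z')\}$ of a continuous function.
\item[(b)] For each $\rho\in(0,R]$ we have $|g_\eps|\le L\rho$ in $\{|z'|<\rho\}$ when $\eps$ is small.
\end{enumerate}
We denote by $e$ the direction of the $z_n$-axis.

If $y_0\ne0$, take $e=(\hat x_0,-\hat y_0)/\sqrt2$. In a ball of radius $c\min\{|x_0|,|y_0|\}$ about $X_0$, moving in any direction within an angle $\pi/6$ of $e$ increases $|x|$ and decreases $|y|$. So $E_\eps$ and $E$ are epigraphs of uniformly Lipschitz functions there, and these functions converge uniformly. Thus (a) and (b) hold with $L$ universal and $R$ a universal multiple of $\min\{|x_0|,|y_0|\}$.

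If $y_0=0$, then $|x_0|=1$ by \eqref{eq:hbounds}, and we may assume that $X_0=X_\star$. Write $x=(x_1,x')$ and take $z_n=x_1-1$ and $g_\eps=(h_\eps(|y|)^2-|x'|^2)^{1/2}-1$. By Lemma~\ref{lem:nocollapse}, (a) and (b) hold with $L=1/\eta$ and $R=\eta/4$.

Now let $\eps<r\le R/2$ and $A\subset B_r(X_0)\setminus E_\eps$. Write $u=u_{E_\eps}$ and $W=K_\eps*u$, and let $d=g_\eps(z')-z_n$ be the depth below the graph. Fix $X\in A$. Then $0\le d(X)\le2Lr$, the point $\bar X=X+d(X)e$ lies on $\partial E_\eps$, and
\[
W(\bar X)-W(X)=\int_{\R^n}K_\eps(X-Y)\big(u(Y+d(X)e)-u(Y)\big)\dd Y .
\]
Let $\mathcal Z=\{|z'|<R,\ |z_n|<2LR\}$. The function $K_\eps(X-\cdot)\chi_{\mathcal Z^c}$ has total variation at most $CR^{-1-s}$, so $\mathcal Z^c$ contributes at least $-Cd(X)R^{-1-s}$. In $\mathcal Z$, the bracket equals $2$ on $\{0\le d(Y)<d(X)\}$ and vanishes elsewhere. The part of this set with $r<|z'|<2r$ is disjoint from $A$, has measure $c\,d(X)r^{n-1}$, and by (b) lies within distance $Cr$ of $X$. Hence
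\[
W(\bar X)-W(X)\ge2\int_{A\cap\{d<d(X)\}}K_\eps(X-Y)\dd Y+d(X)\big(c\,r^{-1-s}-CR^{-1-s}\big),
\]
where $c$ and $C$ depend only on $n$, $s$ and $L$. We fix $r/R$ so small that the last term is non-negative.

We integrate over $X\in A$. The level sets of $d$ have measure zero, so by symmetry the first term on the right integrates to $I_\eps(A,A)$. Also, $W(\bar X)=O(\eps)$ by \eqref{eq:approx}, and
\[
\int_AW=I_\eps(A,E_\eps)-I_\eps(A,E_\eps^c\setminus A)-I_\eps(A,A).
\]
We obtain
\begin{equation}\label{eq:mineps}
I_\eps(A,E_\eps)\le I_\eps(A,E_\eps^c\setminus A)+O(\eps).
\end{equation}

To prove \eqref{eq:min}, let $A\subset B_r(X_0)\setminus E$. We may assume that $I(A,E^c\setminus A)<\infty$, and then $I(A,A^c)<\infty$ by \eqref{eq:per}. We apply \eqref{eq:mineps} to $A\setminus E_\eps$ and let $\eps\to0$, using Fatou's lemma on the left and dominated convergence on the right. This gives \eqref{eq:min}. The inequality for $E^c$ is obtained by replacing $e$ with $-e$.
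\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Near points with $y\ne0$, the boundary of $E$ is a Lipschitz graph. At points with $y=0$, it is touched by the ball $B_1\subset E^c$. By Lemma~\ref{lem:min} and (F1), the set $E$ is stationary.

We show that $E$ is asymptotic to $\cC$. Let $R_j\to\infty$. Along a subsequence, $E/R_j$ converges in $L^1_{\rm loc}$ to a set $F$ with $u_F\in\mathcal M$. By \eqref{eq:per}, the function $\Theta$ in (F3) is bounded, so the integral in (F3) over $\{|\mathbf X|>\delta R_j\}$ tends to $0$ for each $\delta>0$. The extensions of $u_{E/R_j}$ converge to that of $u_F$ in $C^1_{\rm loc}(\R^n\times(0,\infty))$. The latter is therefore homogeneous of degree zero, and $F$ is a cone. By monotonicity and \eqref{eq:hbounds}, $F=\{|y|<\alpha'|x|\}$ for some $\alpha'\in[\eta,1/\eta]$.

Far from the origin, \eqref{eq:hbounds} gives $\min\{|x|,|y|\}\ge c|X|$ on $\partial E$. Hence, by Lemma~\ref{lem:min}, in a fixed neighbourhood of any point of $\partial F\setminus\{0\}$ the sets $E/R_j$ are minimisers with uniformly Lipschitz boundaries. By (F2) the boundaries converge smoothly. Consequently $H_F=0$ away from the origin, and so $\alpha'=\alpha$. Since the sequence $R_j$ was arbitrary, $E$ is asymptotic to $\cC$. Lemma~\ref{lem:graph} now shows that $h$ is a profile, and $h(0)=1$ by \eqref{eq:hbounds}.
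\end{proof}

\section{Jacobi fields and behaviour at infinity}\label{sec:jac}

In this section $n\ge3$. For $v\in\R^n$ and a $p\times q$ matrix $M$, let
\[
\zeta_{v,M}(X)=\big(v+(My,-M^Tx)\big)\cdot\nu(X).
\]
By Lemma~\ref{lem:killing}, this is a Jacobi field on $\Sigma$, and also on the boundary of any stationary set asymptotic to $\cC$. Let $(a,b)=(1,\alpha)/\sqrt{1+\alpha^2}$. Points of $\Sigma$ have the form $r\omega$, where $\omega=(a\hat x,b\hat y)$ lies in the link $\Lambda=a\Sph^{p-1}\times b\Sph^{q-1}$. There $\nu=(b\hat x,-a\hat y)$, and so
\begin{equation}\label{eq:zeta}
\zeta_{v,M}=v\cdot(b\hat x,-a\hat y)+r\,\hat x\cdot M\hat y\qquad\text{on }\Sigma .
\end{equation}

\begin{prop}\label{prop:liou}
There is $\gamma=\gamma(p,q,s)\in(0,s)$ such that every Jacobi field $\psi$ on $\Sigma$ with $|\psi|\le C(r^{-\gamma}+r^{1+\gamma})$ is of the form \eqref{eq:zeta}.
\end{prop}

\begin{proof}
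Let $\mu=(n+s)/2$ and $\beta=(n-2-s)/2$. Note that $\beta>0$ and $\mu=\beta+1+s$.

\emph{Step 1: separation of variables.} For $\omega,\omega'\in\Lambda$ write
\[
t_1=\hat x\cdot\hat x',\qquad t_2=\hat y\cdot\hat y',\qquad t=\omega\cdot\omega'=a^2t_1+b^2t_2 .
\]
Let $\mathcal Y$ be the product of spherical harmonics of degree $j$ in $\hat x$ and degree $k$ in $\hat y$. On $\Sph^0$ only the degrees $0$ and $1$ occur. Let $P_{jk}(t_1,t_2)$ be the corresponding zonal function, with $P_{jk}(1,1)=1$. In particular,
\[
P_{00}=1,\qquad P_{10}=t_1,\qquad P_{11}=t_1t_2,\qquad P_{20}=t_1^2-\frac{1-t_1^2}{p-1}.
\]
We substitute $Y=re^\sigma\omega'$ in $\cJ_\cC$ and use the Funk--Hecke formula. This gives
\[
\cJ_\cC\big(r^{-\beta}f(\log r)\mathcal Y\big)=r^{-\beta-1-s}\,(\mathcal A_{jk}f)(\log r)\,\mathcal Y,
\]
where, for a real constant $c_{jk}$,
\begin{gather*}
\mathcal A_{jk}f(\tau)=c_{jk}f(\tau)+\int_0^\infty\big(f(\tau+\sigma)+f(\tau-\sigma)-2f(\tau)\big)\kappa_{jk}(\sigma)\dd\sigma,\\
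\kappa_{jk}(\sigma)=\int_\Lambda\frac{P_{jk}(t_1,t_2)}{(2\cosh\sigma-2t)^\mu}\dd\omega' .
\end{gather*}
For $|\re z|<\mu$, define $m_{jk}(z)$ by $\mathcal A_{jk}e^{z\tau}=m_{jk}(z)e^{z\tau}$. Equivalently, if we write $Y=\rho\omega'$ and $\langle\varphi\rangle=\PV\int_\Sigma\varphi(Y)K(\omega-Y)\dd\cH(Y)$, then
\begin{equation}\label{eq:symbol}
m_{jk}(z)=\big\langle\rho^{z-\beta}P_{jk}-\nu(\omega)\cdot\nu(\omega')\big\rangle .
\end{equation}

\emph{Step 2: each $m_{jk}$ has at most one zero in $\{0<\re z<\mu\}$, and it is real and simple.} The generating function of the Gegenbauer polynomials gives, for $\sigma>0$,
\[
(2\cosh\sigma-2t)^{-\mu}=\sum_{l\ge0}C_l^\mu(t)\,e^{-(\mu+l)\sigma}.
\]
Since $\mu>(n-2)/2$, each $C_l^\mu$ is a non-negative combination of the polynomials $C_i^{(n-2)/2}$. By the addition theorem, $C_l^\mu(\omega\cdot\omega')$ is then a positive semi-definite kernel on $\Sph^{n-1}$, and hence on $\Lambda$ (see \cite[Sections 7.1 and 9.6]{AAR} for both facts). Its eigenvalue on $\mathcal Y$ is $a_l=\int_\Lambda C_l^\mu(t)P_{jk}\dd\omega'$, so $a_l\ge0$. Not all $a_l$ vanish, since $\kappa_{jk}(\sigma)\to\infty$ as $\sigma\to0$. With $\mu_l=\mu+l$, we find
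\[
m_{jk}(z)=c_{jk}+\sum_{l\ge0}a_l\Big(\frac{2\mu_l}{\mu_l^2-z^2}-\frac2{\mu_l}\Big),\qquad
\im m_{jk}(z)=\im(z^2)\sum_{l\ge0}\frac{2a_l\mu_l}{|\mu_l^2-z^2|^2}.
\]
The first formula shows that $m_{jk}'>0$ on $(0,\mu)$, and the second excludes non-real zeros. The second also gives $|m_{jk}(z)|\ge c|z|^{-3}$ when $|z|$ is large and $\re z$ lies in a compact subset of $(0,\mu)$.

\emph{Step 3: the low modes.} From \eqref{eq:symbol} and the Jacobi fields \eqref{eq:zeta},
\begin{equation}\label{eq:low}
m_{00}(\beta)>0,\qquad m_{10}(\beta)=m_{01}(\beta)=0,\qquad m_{11}(\beta+1)=0 .
\end{equation}
We claim that $m_{20}(\beta+1)<0$ when $p\ge2$. Subtracting $m_{11}(\beta+1)$, we have
\begin{equation}\label{eq:m20}
m_{20}(\beta+1)=\langle\rho\,(t_1^2-t_1t_2)\rangle-\frac{\langle\rho\,(1-t_1^2)\rangle}{p-1}.
\end{equation}
Here the kernel is $K=(1-2\rho t+\rho^2)^{-\mu}$. Let $G=(1-2\rho t+\rho^2)^{1-\mu}/(n+s-2)$. Direct differentiation gives
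\begin{equation}\label{eq:G}
\partial_{t_1}G=a^2\rho K,\qquad
\partial_\rho(\rho^{n-1}G)=\rho^{n-2}\big((1-s)G+(1-\rho t)K\big).
\end{equation}
Set $T=\int_0^\infty\rho^{n-2}\int_\Lambda t_1G\dd\omega'\dd\rho$. The first identity and an integration by parts on $\Sph^{p-1}$ yield
\[
a^2\langle\rho\,(1-t_1^2)\rangle=(p-1)T .
\]
In particular $0<T<\infty$.

Next, multiply the second identity in \eqref{eq:G} by $t_1$ and integrate in $\rho$ and $\omega'$ over $\Sigma\setminus B_\delta(\omega)$. There is no boundary term at infinity, because $t_1$ has zero average and so $\int_\Lambda t_1G\dd\omega'=O(\rho^{1-n-s})$. On $\partial B_\delta(\omega)$ the function $G$ is constant, so by the divergence theorem in $\Sigma\cap B_\delta(\omega)$ the boundary term there is $O(\delta^{1-s})$. Hence $(1-s)T=\langle t_1(\rho t-1)\rangle$. By \eqref{eq:symbol} and \eqref{eq:low} we have $\langle t_1(\rho t_2-1)\rangle=m_{11}(\beta+1)-m_{10}(\beta)=0$. Since $t-t_2=a^2(t_1-t_2)$, subtraction gives
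\[
a^2\langle\rho\,(t_1^2-t_1t_2)\rangle=(1-s)T .
\]
Inserting these two formulas into \eqref{eq:m20}, we conclude that
\[
m_{20}(\beta+1)=-sT/a^2<0 .
\]
In the same way, $m_{02}(\beta+1)<0$ when $q\ge2$.

\emph{Step 4: the higher modes.} We have
\[
(2\cosh\sigma-2t)^{-\mu}=\frac1{\Gamma(\mu)}\int_0^\infty\xi^{\mu-1}e^{-2\xi\cosh\sigma}e^{2\xi a^2t_1}e^{2\xi b^2t_2}\dd\xi .
\]
For $\xi>0$, the eigenvalue of the kernel $e^{\xi t_1}$ on harmonics of degree $j$ is the modified Bessel function $I_{j+p/2-1}(\xi)$, up to a positive factor independent of $j$. It is positive and decreasing in $j$. Hence $\kappa_{jk}$ is decreasing in $j$ and in $k$, and by \eqref{eq:symbol} so is $m_{jk}(z)$ for real $z$. In particular, $m_{jk}\le m_{20}$ on $(0,\mu)$ if $j\ge2$, and $m_{jk}\le m_{02}$ if $k\ge2$.

\emph{Step 5: conclusion.} Choose $\gamma>0$ with $2\gamma<\min\{\beta,s\}$, so small that $m_{00}(\beta-2\gamma)>0$ and that $m_{20}$ and $m_{02}$, when they occur, are negative at $\beta+1+2\gamma$. By Steps 2--4, the only zeros of the functions $m_{jk}$ in the strip $\{\beta-2\gamma\le\re z\le\beta+1+2\gamma\}$ are the three listed in \eqref{eq:low}.

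Since $\cJ_\cC$ commutes with $O(p)\times O(q)$, the function $f(\tau)=e^{\beta\tau}\int_\Lambda\psi(e^\tau\omega)\mathcal Y(\omega)\dd\omega$ solves $\mathcal A_{jk}f=0$. By (F4) and scaling, $f$ and each of its derivatives are $O(e^{(\beta-\gamma)\tau}+e^{(\beta+1+\gamma)\tau})$. By Lemma~\ref{lem:conv}, the components of $\psi$ of degrees $(1,0)$ and $(0,1)$ are independent of $r$, the component of degree $(1,1)$ is proportional to $r$, and all the others vanish. This is \eqref{eq:zeta}.
\end{proof}

We now apply Proposition~\ref{prop:liou} to the Jacobi field $X\cdot\nu$ generated by dilations, which keeps the analysis linear. The idea of subtracting rigid motions at each scale goes back to \cite{AA81}, and our compactness argument is modelled on \cite{Ser15}.

\begin{prop}\label{prop:decay}
Let $E$ be stationary and asymptotic to $\cC$. Then, after a translation,
\[
E=\{b^2|x|^2-a^2|y|^2+\Phi(X)>0\}
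\]
for a smooth function $\Phi$ with $|\Phi(X)|\le C(1+|X|)^{1-\gamma}$ and $|\nabla\Phi(X)|\le C(1+|X|)^{-\gamma}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:killing}, $\psi=X\cdot\nu$ is a Jacobi field on $\partial E$, and $\psi=o(|X|)$ at infinity. Let $A_\rho=\partial E\cap\{\rho\le|X|\le4\rho\}$. By \eqref{eq:zeta} and the convergence to the cone, there is $\rho_0\ge1$ such that
\begin{equation}\label{eq:norm}
\|\zeta_{v,M}\|_{L^\infty(A_\rho\cap A_{2\rho})}\ge c\,(|v|+\rho|M|)\qquad\text{for all }\rho\ge\rho_0 .
\end{equation}
Below, $\rho$ ranges over the radii $2^i\rho_0$ with $i\ge0$. Let
\[
D(\rho)=\min_{v,M}\|\psi-\zeta_{v,M}\|_{L^\infty(A_\rho)},
\]
and let $(v_\rho,M_\rho)$ attain the minimum. For $\delta>0$ put $\phi_\delta(\rho)=\rho^{-\gamma}+\delta\rho^{1+\gamma}$. Since $D(\rho)\le4\rho$, the number $N_\delta=\sup_\rho D(\rho)/\phi_\delta(\rho)$ is finite. By \eqref{eq:norm},
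\begin{equation}\label{eq:step}
|v_{2\rho}-v_\rho|+\rho|M_{2\rho}-M_\rho|\le CN_\delta\,\phi_\delta(\rho).
\end{equation}

We claim that $N_\delta$ stays bounded as $\delta\to0$. Suppose not. Then there are $\delta_j\to0$ and radii $\rho_j$ such that $N_{\delta_j}\to\infty$ and $D(\rho_j)\ge\frac12N_{\delta_j}\phi_{\delta_j}(\rho_j)$. Necessarily $\rho_j\to\infty$. The functions
\[
\psi_j(X)=\frac{(\psi-\zeta_{v_{\rho_j},M_{\rho_j}})(\rho_jX)}{D(\rho_j)}
\]
are Jacobi fields on $\partial E/\rho_j$. We have $\phi_\delta(\lambda\rho)\le\max\{\lambda^{-\gamma},\lambda^{1+\gamma}\}\phi_\delta(\rho)$ for all $\lambda>0$. Summing \eqref{eq:step} over the scales between $\rho_j$ and $\rho_j|X|$ therefore gives
\begin{equation}\label{eq:growth}
|\psi_j(X)|\le C\big(|X|^{-\gamma}+|X|^{1+\gamma}\big)
\end{equation}
when $\rho_j|X|\ge\rho_0$. When $\rho_j|X|<\rho_0$, we sum down to the scale $\rho_0$ and use $D(\rho_j)\ge\rho_j^{-\gamma}$. This gives $|\psi_j(X)|\le C\rho_j^\gamma$, so \eqref{eq:growth} holds there too.

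By \eqref{eq:area}, \eqref{eq:growth} and $\gamma<s$, the contributions of small and of large $|Y|$ to the Jacobi equation are small, uniformly in $j$. By (F4), a subsequence of $\psi_j$ converges smoothly, away from the origin, to a Jacobi field $\psi_\infty$ on $\Sigma$ that satisfies \eqref{eq:growth}. By the definition of $D$, the supremum of $|\psi_\infty-\zeta_{v,M}|$ over $\Sigma\cap\{1\le|X|\le4\}$ is at least $1$ for all $v$ and $M$. This contradicts Proposition~\ref{prop:liou} and proves the claim.

Letting $\delta\to0$, we see that $D(\rho)$ and the left-hand side of \eqref{eq:step} are $O(\rho^{-\gamma})$. Hence $(v_\rho,M_\rho)$ converges to some $(v,M)$, and $\psi-\zeta_{v,M}=O(|X|^{-\gamma})$. Since $\psi=o(|X|)$, \eqref{eq:norm} forces $M=0$. We now move the origin to $v$, which leaves $E$ asymptotic to $\cC$. Using (F4) once more, the function $\psi=X\cdot\nu$ satisfies
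\begin{equation}\label{eq:psi}
|\psi|+|X|\,|\nabla_{\partial E}\psi|\le C|X|^{-\gamma}\qquad\text{for large }|X| .
\end{equation}

Outside a ball, $\partial E$ consists of the points $r(\cos\vartheta\,\hat x,\sin\vartheta\,\hat y)$, where $\vartheta=\vartheta(r,\hat x,\hat y)$. As $r\to\infty$, $\vartheta$ tends to $\vartheta_0=\arctan\alpha$ and all its derivatives with respect to $(\log r,\hat x,\hat y)$ tend to zero. Computing the normal gives
\[
r^2\partial_r\vartheta=\psi\,\Big(1+r^2(\partial_r\vartheta)^2+\frac{|\nabla_{\hat x}\vartheta|^2}{\cos^2\vartheta}+\frac{|\nabla_{\hat y}\vartheta|^2}{\sin^2\vartheta}\Big)^{1/2}.
\]
We integrate this identity and its angular derivatives from $r=\infty$. By \eqref{eq:psi},
\begin{equation}\label{eq:angle}
|\vartheta-\vartheta_0|+r|\partial_r\vartheta|+|\nabla_{\hat x}\vartheta|+|\nabla_{\hat y}\vartheta|\le Cr^{-1-\gamma}.
\end{equation}
Note that $b^2|x|^2-a^2|y|^2=|x|^2-r^2\cos^2\vartheta_0$. For large $r$ we can thus take $\Phi=r^2(\cos^2\vartheta_0-\cos^2\vartheta)$, multiplied by a $0$-homogeneous cut-off that equals $1$ near $\Sigma$ and vanishes near $\{x=0\}\cup\{y=0\}$. In a bounded region, we patch with any smooth defining function of $E$ by a partition of unity.
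\end{proof}

\section{Symmetry}\label{sec:sym}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Translate $E$ as in Proposition~\ref{prop:decay}, so that $E=\{\Psi>0\}$ with $\Psi=b^2|x|^2-a^2|y|^2+\Phi$. Fix a unit vector $e\in\R^p\times\{0\}$. For $\lambda>0$, let $\Pi_\lambda=\{X\cdot e>\lambda\}$ and let $Q_\lambda$ be the reflection across $\partial\Pi_\lambda$. For $X\in\Pi_\lambda$ we have $|Q_\lambda(X)|\le|X|$ and
\[
|\Phi(X)-\Phi(Q_\lambda(X))|\le C(1+|X|)^{-\gamma}(X\cdot e-\lambda).
\]
This follows from the bound on $\nabla\Phi$ if $|X|\le1$ or $X\cdot e-\lambda\le|X|/4$, and from the bound on $\Phi$ otherwise. Therefore
\begin{equation}\label{eq:far}
\Psi(X)-\Psi(Q_\lambda(X))\ge(X\cdot e-\lambda)\big(4b^2\lambda-C(1+|X|)^{-\gamma}\big)\qquad\text{in }\Pi_\lambda,
\end{equation}
with $C$ independent of $\lambda$. We claim that, for every $\lambda>0$,
\begin{equation}\label{eq:incl}
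X\in\Pi_\lambda\ \text{ and }\ Q_\lambda(X)\in E\qquad\Longrightarrow\qquad X\in E .
\end{equation}

By \eqref{eq:far}, this holds for large $\lambda$. Let $\lambda_\ast$ be the infimum of the numbers $\lambda_0>0$ such that it holds for all $\lambda\ge\lambda_0$, and suppose that $\lambda_\ast>0$. By continuity, $w=u_E-u_E\circ Q_{\lambda_\ast}$ is non-negative a.e.\ in $\Pi_{\lambda_\ast}$. It is not a.e.\ zero, since by \eqref{eq:far} distant points of $\partial E\cap\Pi_{\lambda_\ast}$ are reflected into $\{\Psi<0\}$. Thus Proposition~\ref{prop:hopf} applies.

By the definition of $\lambda_\ast$, there are $\lambda_j\to\lambda_\ast$ and $X_j\in\Pi_{\lambda_j}\setminus E$ with $Q_{\lambda_j}(X_j)\in E$. By \eqref{eq:far} the points $X_j$ are bounded, so we may assume that $X_j\to X$. Then $X\notin E$ and $Q_{\lambda_\ast}(X)\in\overline E$. There are two cases.

\emph{Case 1:} $X\in\Pi_{\lambda_\ast}$. Since $w\ge0$ near $X$, both $X$ and $Q_{\lambda_\ast}(X)$ lie on $\partial E$. This contradicts Proposition~\ref{prop:hopf}(i).

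\emph{Case 2:} $X\in\partial\Pi_{\lambda_\ast}$. Then $X\in\partial E$, and $\nu(X)\cdot e>0$ by Proposition~\ref{prop:hopf}(ii). So $E$ is an epigraph in the direction $e$ near $X$. This is impossible, because $Q_{\lambda_j}(X_j)\in E$, $X_j\notin E$, and $X_j-Q_{\lambda_j}(X_j)$ is a positive multiple of $e$.

This proves \eqref{eq:incl} for all $\lambda>0$ and all unit vectors $e\in\R^p\times\{0\}$. If $|x|>|x'|$, we apply it to the hyperplane that bisects $(x,y)$ and $(x',y)$, and find that $(x',y)\in E$ implies $(x,y)\in E$. Since $E$ is open, the same is true when $|x|=|x'|$. We then repeat the argument for $\R^n\setminus\overline E$, with $-\Psi$ in place of $\Psi$ and $e\in\{0\}\times\R^q$. Altogether, $u_E\in\mathcal M$. Lemma~\ref{lem:graph} provides the profile $h$, and its expansion at infinity follows from \eqref{eq:angle}.
\end{proof}

\appendix

\section{Technical lemmas}\label{sec:app}

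Both lemmas below are of a standard type. For the first, compare \cite{DdPW18,CFSW18,CFMN18}.

\begin{lem}\label{lem:killing}
Let $E$ be either $\cC$ or a stationary set satisfying \eqref{eq:area}, and let $X$ be a smooth point of $\partial E$. If $e\cdot\nu(X)=0$, then
\begin{equation}\label{eq:tang}
\lim_{\eps\to0}\int_{\partial E}e\cdot\nu(Y)K_\eps(X-Y)\dd\cH(Y)=\PV\int_{\partial E}e\cdot\nu(Y)K(X-Y)\dd\cH(Y)=0 .
\end{equation}
Moreover, if $\xi(Y)=v+SY+cY$ with $v\in\R^n$, $S$ skew-symmetric and $c\in\R$, then $\xi\cdot\nu$ is a Jacobi field.
\end{lem}

\begin{proof}
In graph coordinates $z'$ over the tangent plane at $X$, the even part of the first integrand in \eqref{eq:tang} is $O(|z'|^{2-n-s})$, uniformly in $\eps$. This gives the first equality, locally uniformly in $X$ and $e$. The first integral equals $\frac12e\cdot\nabla(K_\eps*u_E)(X)$, and $K_\eps*u_E\to-H_E=0$ on the smooth part of $\partial E$. Hence the limit is zero.

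Let $e$ be the tangential part of $\xi(X)$. Then
\[
\cJ_E(\xi\cdot\nu)(X)=\PV\int_{\partial E}\big(e+S(Y-X)+c(Y-X)\big)\cdot\nu(Y)K(X-Y)\dd\cH(Y).
\]
The first term vanishes by \eqref{eq:tang}. The second vanishes because the field $S(Y-X)K(X-Y)$ is divergence-free and tangent to spheres centred at $X$. The field $(Y-X)K(X-Y)$ has divergence $-sK(X-Y)$, so the third term equals $-\frac{cs}2H_E(X)=0$.
\end{proof}

\begin{lem}\label{lem:conv}
Let $\mathcal A=\mathcal A_{jk}$ and $m=m_{jk}$ be as in the proof of Proposition~\ref{prop:liou}, and let $0<z_1<z_1'<z_2'<z_2<\mu$ with $m(z_1)m(z_2)\ne0$. Suppose that $f$ is smooth, that $\mathcal Af=0$, and that $f$ and each of its derivatives are $O(e^{z_1'\tau}+e^{z_2'\tau})$. If $m$ has no zero in $(z_1,z_2)$, then $f=0$. If $m$ has a zero $z_0$ there, then $f$ is a multiple of $e^{z_0\tau}$.
\end{lem}

\begin{proof}
Using a smooth cut-off, write $f=f_++f_-$ with $f_+=0$ for $\tau\le0$ and $f_-=0$ for $\tau\ge1$. Let $g=\mathcal Af_+=-\mathcal Af_-$. Since $\kappa_{jk}(\sigma)=O(e^{-\mu\sigma})$ for $\sigma\ge1$, the function $g$ and its derivatives are $O(e^{-\mu|\tau|})$. So $\hat g(z)=\int_\R g(\tau)e^{-z\tau}\dd\tau$ is holomorphic in $\{|\re z|<\mu\}$, and it decays faster than any power of $|z|$ in the strip $\{z_1\le\re z\le z_2\}$. We have $m\hat f_+=\hat g$ on $\{\re z=z_2\}$ and $m\hat f_-=-\hat g$ on $\{\re z=z_1\}$. By Fourier inversion,
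\[
f(\tau)=\frac1{2\pi i}\Big(\int_{\re z=z_2}-\int_{\re z=z_1}\Big)\frac{\hat g(z)}{m(z)}\,e^{z\tau}\dd z .
\]
By Step 2 in the proof of Proposition~\ref{prop:liou}, $1/m$ grows at most polynomially in the strip and has at most one pole there, which is real and simple. The result follows from the residue theorem.
\end{proof}

\end{document}
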